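\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,palatino,parskip}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Int}{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{lma}[equation]{Lemma}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rmk}[equation]{Remark}

\title{The parametric h-principle for Lagrangian caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in each dimension $n\ge 3$, the space of exact Lagrangian caps of a loose Legendrian submanifold is weakly homotopy equivalent to the space of formal caps. Such caps, and the non-uniruled closed Lagrangian submanifolds built from them, are therefore determined up to Hamiltonian isotopy by topological data. We deduce the full h-principle for exact embeddings of flexible Weinstein domains, and for the group of exact symplectomorphisms of a flexible Weinstein manifold. The argument uses no Whitney trick, and it gives a new proof of the existence of caps.
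\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
A one-form with non-degenerate differential will be called a \emph{Liouville form}. Let $(Y,\alpha)$ be a closed contact manifold of dimension $2n-1$. A symplectic manifold $(X,\omega)$ is said to have a \emph{negative end} if it contains a closed subset identified with
\[((-\infty,0]\times Y,\,d(e^t\alpha)).\]
We call $X$ \emph{exact} if we are also given a primitive of $\omega$ which equals $e^t\alpha$ on this end. Nothing is assumed about the rest of $X$. Examples are symplectisations, the complement of a point in any symplectic manifold, and the complement of the skeleton in a Liouville manifold.

Fix a closed Legendrian submanifold $\Lambda\subset Y$, and a connected $n$-manifold $L$ which is the union of a compact set and the end $(-\infty,0]\times\Lambda$. A \emph{smooth cap} is an embedding $f\colon L\to X$ that agrees with the inclusion of this cylinder outside of a compact set. It is a \emph{Lagrangian cap} if $f^*\omega=0$. When $X$ is exact, the cap is \emph{exact} if the Liouville form pulls back to the differential of a compactly supported function.

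\begin{dfn}
A \emph{formal cap} consists of a smooth cap $f$ with $[f^*\omega]=0\in H^2_c(L;\RR)$, together with a homotopy $F_s\colon TL\to TX$ of injective bundle maps covering $f$, such that $F_0=df$, the image of $F_1$ is Lagrangian, and $F_s=df$ outside of a compact set.
\end{dfn}

The cohomological condition is automatic if $X$ is exact. A Lagrangian cap is a formal cap with $F_s\equiv df$. All families below are smooth and compact, and the compact sets and neighbourhoods occurring in their description are independent of the parameters. To say that the inclusion of genuine objects into formal ones is a \emph{weak homotopy equivalence} thus means the following. Every formal family over a closed disc $P$ which is genuine over $\partial P$ can be deformed to a genuine family, while staying genuine over $\partial P$.

Let $Z$ be the front of the zero-section of $J^1(\RR)$ with one zigzag inserted; a convenient shape is fixed in Section \ref{sec:leg}. Write $\Lambda_Z\subset J^1(\RR^{n-1})$ for the product of this Legendrian arc with the zero-section of $T^*\RR^{n-2}$.

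\begin{dfn}\label{dfn:loose}
For $n\ge3$ we say that $\Lambda$ is \emph{loose} if there is an open set $\mathcal U\subset Y$ for which $(\mathcal U,\mathcal U\cap\Lambda)$ is contactomorphic to $(J^1(\RR^{n-1}),\Lambda_Z)$.
\end{dfn}

This says that some component is loose in the complement of the others, in the sense of Murphy \cite{Mur}. Indeed, $\mathcal U$ contains her loose charts. Conversely, by her classification, a loose component is isotopic to the result of inserting zigzags along the boundary of a domain of Euler characteristic zero in a chart $J^1(\RR^{n-1})$, and this produces a set $\mathcal U$ as above.

Eliashberg and Murphy \cite{EM} discovered that loose Legendrian submanifolds have exact caps whenever topology allows it. Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} concatenated such caps with non-exact fillings to obtain closed Lagrangian submanifolds of $\CC^n$. Dimitroglou Rizell \cite{DR} then showed that the latter are non-uniruled and of infinite relative Gromov width, and that the existence of an exact cap forces the Chekanov--Eliashberg algebra to be acyclic. Holomorphic discs thus see very little of a cap. It is natural to ask whether there is anything to see, that is, whether caps are also \emph{classified} by topology.

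\subsection{Results}
\subsubsection{The space of caps}
Our main result answers this question for any number of parameters.

\begin{thm}\label{thm:caps}
Let $n\ge3$ and let $\Lambda$ be loose. The inclusion of the space of Lagrangian caps $L\to X$ into the space of formal caps is a weak homotopy equivalence. If $X$ is exact, the same holds for the space of exact Lagrangian caps.
\end{thm}

No assumption is made on the fundamental group, the size, or the behaviour at infinity of $X$. Some assumption on $\Lambda$ is needed. For instance, the standard Legendrian sphere has formal caps, obtained by removing a ball from a Lagrangian torus, but it has no exact cap.

\begin{cor}\label{cor:caps}
Let $n\ge 3$, let $\Lambda$ be loose, and let $X$ be exact.
\begin{enumerate}
\item Two formally isotopic exact caps are related by a compactly supported Hamiltonian isotopy.
\item Suppose that the exact cap $f$ is isotopic, through smooth caps, to $g$. Let $U$ be an open set containing $g(L)$ and $\{t\le -T\}$ for some $T$. Then a compactly supported Hamiltonian isotopy moves $f(L)$ into $U$.
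\item Fix a Lagrangian filling of $\Lambda$, not necessarily exact, in a Liouville manifold with contact boundary $Y$. The Hamiltonian isotopy class of its concatenation with an exact cap in $\RR\times Y$ depends only on the formal isotopy class of the cap.
\end{enumerate}
\end{cor}
\begin{proof}
An isotopy of exact caps extends to a compactly supported Hamiltonian isotopy, which gives (1). For (2), transport the formal structure of $f$ along the isotopy. Theorem \ref{thm:caps} applied to $U$ gives an exact cap in $U$ which is formally isotopic to $f$ in $X$, and we conclude by (1). For (3), translate the isotopy from (1) far enough in the positive $t$-direction and concatenate. The amount of translation does not affect the Hamiltonian isotopy class, as observed in \cite[Section 2]{DR}.
\end{proof}

Part (3) applies in particular to the non-uniruled Lagrangian submanifolds of $\CC^n$ considered in \cite{DR}.

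\subsubsection{Implications for flexible Weinstein manifolds}
A Weinstein domain $(W,\lambda)$ of dimension $2n\ge6$ is \emph{flexible} if it is built by attaching handles one at a time, each handle of index $n$ along a loose sphere; see \cite{CE} and \cite[Section 2.2]{MS}. An embedding $g\colon W\to (X,\lambda_X)$ of codimension zero is \emph{exact} if $g^*\lambda_X-\lambda$ is exact. A \emph{formal symplectic embedding} is a smooth embedding $g$ together with a path of non-degenerate two-forms from $d\lambda$ to $g^*d\lambda_X$.

\begin{thm}\label{thm:emb}
Let $W$ be a flexible Weinstein domain of dimension $2n\ge6$. Let $X$ be a $2n$-manifold with a Liouville form whose Liouville flow exists for all positive times. The inclusion of the space of exact embeddings $W\to X$ into the space of formal symplectic embeddings is a weak homotopy equivalence.
\end{thm}

Write $\overline W$ for the completion of $W$. A \emph{formal symplectomorphism} of $\overline W$ is a formal symplectic embedding $\overline W\to\overline W$ which is a diffeomorphism. In the next statement there is no condition at infinity, and we use the $C^\infty_{\mathrm{loc}}$-topology.

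\begin{cor}\label{cor:symp}
Let $W$ be a flexible Weinstein domain of dimension $2n\ge6$.
\begin{enumerate}
\item The inclusion of the group of exact symplectomorphisms of $\overline W$ into the space of formal symplectomorphisms is a weak homotopy equivalence.
\item If $W$ can be displaced from itself in $\overline W$ by a smooth isotopy, then it can be displaced by a compactly supported Hamiltonian isotopy.
\end{enumerate}
\end{cor}

\subsubsection{Persistence under deformations of the symplectic form}
Both theorems come from a version of Moser's stability theorem. Let $\lambda$ be a Liouville form on a manifold $N$ without boundary, and let $P$ be a closed disc. A \emph{deformation} of $\lambda$ is a family $\mu_{b,s}$, $(b,s)\in P\times[0,1]$, of Liouville forms on $N$ which equal $\lambda$ for $s$ near $0$. It is \emph{trivial near} a set $K$ if $\mu_{b,s}=\lambda$ on a neighbourhood of $K$.

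\begin{dfn}
A deformation can be \emph{straightened along} $K$ if there are compactly supported diffeomorphisms $\phi_{b,s}$ of $N$ and compactly supported functions $h_{b,s}$, with $\phi_{b,s}=\id$ and $h_{b,s}=0$ for $s$ near $0$, such that the deformation
\[\phi_{b,s}^*\mu_{b,s}-dh_{b,s}\]
is trivial near $K$.
\end{dfn}

Straightenings can be composed. Moser's flow does not in general provide one, since it may carry $K$ out of $N$ in finite time.

\begin{thm}\label{thm:moser}
Let $n\ge3$, let $(N,\lambda)$ be exact with a negative end, and let $L\subset N$ be a Lagrangian cap of a loose Legendrian submanifold. Every deformation of $\lambda$ which is trivial near $\{t\le -T\}$, for some $T$, can be straightened along $L$.
\end{thm}

Here $N$ may be an arbitrarily thin neighbourhood of the union of $L$ and the end.

\subsection{Earlier work and the idea of the proof}
Surjectivity on $\pi_0$ in Theorems \ref{thm:caps} and \ref{thm:emb} is essentially the content of \cite{EM}. There $X$ is simply connected, there is a further assumption when $n=3$ (see also Yoshiyasu \cite{Yos}), and the double-points of an immersed cap are removed by a Lagrangian Whitney trick. Eliashberg, Ganatra and Lazarev \cite{EGL} proved a uniqueness theorem, up to Weinstein homotopy, for Lagrangian submanifolds with flexible complement. Cieliebak and Eliashberg \cite[Chapter 14]{CE} showed that a formal symplectomorphism of a flexible Weinstein manifold is diffeotopic to a genuine one.

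To our recollection, injectivity on $\pi_0$ in Theorem \ref{thm:emb} is stated and used by Eliashberg, Ogawa and Yoshiyasu \cite{EOY}, who attribute it to a parametric refinement of \cite{EM}. We know of no published proof of that refinement, and of no earlier result on the higher homotopy groups.

Our proof has two parts. In Section \ref{sec:hyp} we straighten deformations along any disc that lies, with positive codimension, inside a symplectic hypersurface. This is an adaptation of Gromov's twisting argument for isosymplectic embeddings \cite[3.4.2]{Gro}, \cite[Section 12.1]{EMi}. It applies to all cells of $L$ except for those of top dimension. It also applies to a top cell that has been tilted slightly, so that it is no longer Lagrangian.

The new ingredient is in Section \ref{sec:squeeze}. We show that the zigzag at the negative end can be used to squeeze the top cell, by a Hamiltonian isotopy, into an arbitrarily thin neighbourhood of the tilted one. This isotopy takes place in a fixed model and does not depend on the parameters, which is why their number plays no role.

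Several ideas behind this step have appeared before. Non-Lagrangian submanifolds are soft in the work of Laudenbach and Sikorav \cite{LS} and of Polterovich \cite{Pol}, and the h-principle in codimension two is compared with flexibility in \cite{EOY}. Approximation by zigzags is used in \cite{Mur} and, for Lagrangian surfaces, by Dimitroglou Rizell \cite{DR2}. Quantitative aspects of Legendrian isotopies and of their Lagrangian traces are studied by Nakamura \cite{Nak} and by Sabloff and Traynor \cite{ST}.

\section{Straightening inside a symplectic hypersurface}\label{sec:hyp}
Apart from the standard neighbourhood and isotopy extension theorems, we use two of Gromov's h-principles for open manifolds, in their parametric and relative forms.

\begin{enumerate}
\item[(G1)] \emph{Symplectic forms} \cite{Gro}, \cite[Sections 7.2 and 10.2]{EMi}. Let $K\subset N$ be a polyhedron of positive codimension and $K_1\subset K$ a subpolyhedron. Let $\mu_c$ be one-forms and $\eta_c$ non-degenerate two-forms near $K$, parametrised by a cube. Assume that $\eta_c=d\mu_c$ near $K_1$, and for $c$ near the boundary of the cube. Then $\mu_c$ can be changed, relative to these two sets, so that near $K$ the forms $d\mu_c$ are non-degenerate and homotopic to $\eta_c$, through non-degenerate forms and relative to the same sets. If $N$ is an open manifold, the same holds with $K=N$ and $K_1=\emptyset$.

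\item[(G2)] \emph{Directed embeddings} \cite{Gro}, \cite[Section 4.4]{EMi}. Let $V\subset N$ be a submanifold, $\Delta\subset V$ a compact polyhedron of positive codimension, and $\Delta_1\subset\Delta$ a subpolyhedron. Let $G_{b,s}\subset TN|_V$ be plane fields which equal $TV$ near $\Delta_1$ and for $s$ near $0$. Then there are embeddings $j_{b,s}$ into $N$ of a neighbourhood of $\Delta$ in $V$, whose tangent planes are arbitrarily close to $G_{b,s}$. They can be taken arbitrarily $C^0$-close to the inclusion, and equal to it near $\Delta_1$ and for $s$ near $0$.
\end{enumerate}

\begin{lma}\label{lem:cell}
Let $A\subset N$ be closed, let $V\subset(N,d\lambda)$ be a symplectic submanifold of codimension two, and let $\Delta\subset V$ be a smoothly embedded closed disc or simplex with $\dim\Delta<\dim V$. A deformation which is trivial near $A$ can be straightened along $\Delta$, with $\phi_{b,s}$ and $h_{b,s}$ supported in $N\setminus A$. In particular it then becomes trivial near $A\cup\Delta$.
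\end{lma}
\begin{proof}
Choose a subpolyhedron $\Delta_1\subset\Delta$ which is a neighbourhood of $\Delta\cap A$ in $\Delta$, and near which the deformation is trivial. We call a family of maps \emph{standard} if it equals the inclusion near $\Delta_1$ and for $s$ near $0$. A family of functions is standard if it vanishes there.

\emph{Step 1: keeping $V$ symplectic.} Lift the paths $s\mapsto d\mu_{b,s}$ to paths of automorphisms $B_{b,s}$ of $TN$ with $B_{b,s}^*d\mu_{b,s}=d\lambda$. We take them to be the identity near $\Delta_1$ and for $s$ near $0$. The planes $B_{b,s}(TV)$ are symplectic for $d\mu_{b,s}$, and this is an open condition. By (G2) there is a closed coordinate ball $V'\subset V$ containing $\Delta$ in its interior, and a standard family of embeddings $j_{b,s}\colon V'\to N$, $C^0$-close to the inclusion, such that
\[\beta_{b,s}:=j_{b,s}^*\mu_{b,s}\]
are Liouville forms. They equal $\lambda|_{V'}$ near $\Delta_1$ and for $s$ near $0$.

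\emph{Step 2: decomposing the error.} For a large integer $m$ write
\[\lambda|_{V'}-\beta_{b,s}=\sum_{i=1}^{m}\left(\beta_{b,(m-i)s/m}-\beta_{b,(m-i+1)s/m}\right).\]
Each summand is a sum of $2n-2$ terms $a\,dw$, where $w$ is a coordinate on $V'$ and $a$ is a standard function whose $C^1$-norm on $V'$ is $O(1/m)$. Fix a standard function $\chi$, independent of $m$, which equals $1$ on the supports of all these coefficients. Then
\[a=\rho_+^2-\rho_-^2,\qquad \rho_\pm:=\tfrac12\left(m^{-1/2}\chi\pm m^{1/2}a\right),\]
and $\rho_\pm^2$ has $C^1$-norm $O(1/m)$. We thus obtain a finite sequence
\[\beta^0=\beta_{b,s},\qquad \beta^{i+1}=\beta^i\pm\rho_i^2\,dw_i,\qquad \beta^M=\lambda|_{V'},\]
where each $\rho_i$ is standard and each $w_i$ is one of the coordinates. Every $\beta^i$ is within $O(1/m)$ of one of the forms $\beta_{b,s'}$ in the $C^1$-norm. For large $m$ all $\beta^i$ are therefore Liouville forms.

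\emph{Step 3: twisting.} We construct standard embeddings $j^i$, $C^0$-close to $j^0:=j_{b,s}$, and standard functions $k^i$, such that
\[(j^i)^*\mu_{b,s}=\beta^i+dk^i.\]
Suppose that $j^i$ is given. Its image is symplectic, and its symplectic normal bundle is trivial over the contractible space $V'\times P\times[0,1]$. After shrinking $V'$ slightly, the symplectic neighbourhood theorem extends $j^i$ to a family of embeddings $\Psi\colon V'\times D^2\to N$ with
\[\Psi^*\mu_{b,s}=\beta^i+dk^i+r^2d\theta+dH,\qquad H|_{V'\times\{0\}}=0.\]
Here $(r,\theta)$ are polar coordinates on a small disc $D^2\subset\CC$. For $\nu\gg0$ put
\[j^{i+1}(v):=\Psi\left(v,\ \nu^{-1/2}\rho_i(v)\,e^{\pm\sqrt{-1}\,\nu w_i(v)}\right).\]
This is an embedding, being a graph. It is $C^0$-close to $j^i$ and agrees with it where $\rho_i=0$. The form $r^2d\theta$ pulls back to $\pm\rho_i^2dw_i$, and $H$ pulls back to a standard function. This completes the induction.

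\emph{Step 4: extension.} The embedding $j^M\colon (V',d\lambda)\to(N,d\mu_{b,s})$ is symplectic. Parallel transport in $s$ identifies its symplectic normal bundle with that of $V'$, by an isomorphism which is the identity near $\Delta_1$ and for $s$ near $0$. The neighbourhood theorem now extends $j^M$ to a standard family of symplectic embeddings $J_{b,s}$ of a neighbourhood of $\Delta$ in $N$. Moreover $J_{b,s}^*\mu_{b,s}-\lambda=dh_{b,s}$, where $h_{b,s}$ extends $k^M$ and is standard.

The closure of $\Delta\setminus\Delta_1$ is disjoint from $A$, and so are its images under $J_{b,s}$, by $C^0$-closeness. We can therefore extend $J_{b,s}$ to an ambient isotopy, and cut off $h_{b,s}$, with compact supports in $N\setminus A$.
\end{proof}

\begin{lma}\label{lem:move}
Suppose that $\mu_{b,s}=\lambda$ on an open set $O$, and that a compactly supported Hamiltonian isotopy of $(N,d\lambda)$ moves the set $K$ into $O$. Then the deformation can be straightened along $K$.
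\end{lma}
\begin{proof}
Denote the isotopy by $\Theta_r$, $r\in[0,1]$. We have $\Theta_r^*\lambda=\lambda+dk_r$, where $k_r$ is compactly supported and $k_0=0$. Choose $s_0>0$ such that $\mu_{b,s}=\lambda$ for $s\le s_0$, and a function $r(s)$ which is $0$ near $0$ and $1$ for $s\ge s_0$. Put $\phi_{b,s}=\Theta_{r(s)}$ and $h_{b,s}=k_{r(s)}$. Then $\phi_{b,s}^*\mu_{b,s}-dh_{b,s}=\lambda$ on $\Theta_1^{-1}(O)$.
\end{proof}

\section{Squeezing a cap with a loose end}\label{sec:squeeze}
This section is devoted to the following statement. The order of the quantifiers matters: the disc $\Delta$ is chosen before its neighbourhood.

\begin{prp}\label{prp:squeeze}
Let $L\subset(N,\lambda)$ be as in Theorem \ref{thm:moser}. There is a closed $n$-disc $D\subset L$ with the following property. For each open set $O$ containing $L\setminus\Int D$ and $\{t\le -T\}$ for some $T$, there are
\begin{itemize}
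\item a closed subset $A$ of $N$ contained in $O$, and
\item a closed $n$-disc $\Delta$ inside a symplectic submanifold $V\subset N$ of codimension two,
\end{itemize}
such that $L$ can be moved into any given neighbourhood of $A\cup\Delta$ by a compactly supported Hamiltonian isotopy.
\end{prp}

\subsection{A Legendrian isotopy with uniform bounds}\label{sec:leg}
Put $k=n-1\ge2$. On $J^1(\RR^k)$ we use the contact form $\alpha_0=dz-p\,dq$ and the coordinates
\[q=(x,u,v)\in\RR\times\RR\times\RR^{k-2},\qquad p=(p_x,p_u,p_v).\]
Fronts are regarded as multi-valued functions of $q$. Multiplying a front by a positive function, adding a function to it, and composing it with a diffeomorphism of the base are all induced by contactomorphisms, so they preserve embeddedness.

To fix the zigzag, consider the embedded Legendrian curve
\[x=\frac{\theta+4\sin\theta}{2\pi},\qquad p_x=1-\frac{\cos\theta}{2},\qquad z=\frac{(7/2-\cos\theta)\sin\theta}{2\pi}\]
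in $J^1(\RR)$. Its front is $1$-periodic, is a graph near the integers, and has one zigzag between consecutive integers. Subtract a smooth $1$-periodic function $g$ so that the front vanishes near the integers. Let $Z$ be the part of the result lying over $[0,1]$, extended by zero. Then $Z$ vanishes outside $[\sigma,1-\sigma]$ for some $\sigma>0$, and
\begin{equation}\label{eq:slopes}
\text{all slopes of $Z+g$ over $[0,1]$ lie in $[1/2,3/2]$.}
\end{equation}
The Legendrian $\Lambda_Z$ has the front $Z(x)$.

For a Legendrian isotopy $\Lambda_r$, let $H_r\colon\Lambda_r\to\RR$ be the value of $\alpha_0$ on the velocity. We say that the isotopy has \emph{rate at most $c$} if
\[H_r(m^+)-H_r(m^-)\le c\,(z(m^+)-z(m^-))\]
whenever $m^\pm\in\Lambda_r$ have the same coordinates $(q,p)$ and $z(m^+)>z(m^-)$. Thus Reeb chords may shrink arbitrarily fast, but their growth is limited.

Isotopies of the base, and the addition of functions, have rate at most $0$, since in these cases $H_r$ is a function of $(q,p)$. So does multiplication by positive functions $a_r(q)$ with $\partial_ra_r\le0$, since then $H_r=z\,\partial_ra_r/a_r$. Rates are unchanged under the scaling $(p,z)\mapsto(\delta p,\delta z)$.

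\begin{lma}\label{lem:leg}
There are a constant $R\ge1$ and a closed ball $B\subset(-1,1)^k$ such that, for all $\delta,\epsilon\in(0,1)$, there is an isotopy $\Lambda_r$, $r\in[0,1]$, of embedded Legendrian submanifolds with $\Lambda_0=\Lambda_Z$ and the following properties.
\begin{enumerate}[(a)]
\item It is supported over $(-5,5)^k$, it has rate at most $R$, and $|p|,|z|,|H_r|\le R$ on $\Lambda_r$.
\item Over $(-4,4)^k$ we have $|p|,|z|\le R\delta$ on $\Lambda_1$. Over $\{x\ge4\}$, $\Lambda_1$ is the zero-section.
\item Over $B$ we have $|p-\delta\,du|\le\epsilon$ and $|z|\le\epsilon$ on $\Lambda_1$.
\end{enumerate}
\end{lma}
\begin{proof}
The isotopy consists of five moves, each parametrised by $r\in[0,1]$. It depends on a large number $\nu$, which is chosen last. All cut-off functions take values in $[0,1]$ and are independent of $\delta,\epsilon,\nu$.

\emph{Move 1: flattening.} Multiply the front by $1-r(1-\delta/\nu)\chi_0(q)$, where $\chi_0$ is supported in $(-5,5)^k$ and equals $1$ on $[-4,4]^k$. The rate is at most $0$, and $p,z,H_r$ are uniformly bounded. Over $(-4,4)^k$ the front is now $\delta\nu^{-1}Z(x)$.

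The remaining moves are supported over $(-4,4)^k$. We describe them for the front $\nu^{-1}Z(x)$, and then scale by $\delta$. It suffices to bound $p,z,H_r$ and the rates uniformly before this scaling.

\emph{Move 2: folding.} Choose a smooth $1$-periodic function $h\colon\RR\to[0,1]$ with $h(\theta)=\theta$ on $[\sigma/2,1-\sigma/2]$. Let $\chi_1$ be supported in $(-4,4)^k$ and equal to $1$ on $[-3,3]^k$. Move the base by the flow of
\[-h(\nu u)\,\chi_1(q)\,\partial_x .\]
The flow preserves $u$ and $v$. Its derivatives, and those of its inverse, are $O(\nu)$, because the $x$-derivative of the vector field is bounded and its other derivatives are $O(\nu)$. Since the front and its slopes are $O(1/\nu)$ to begin with, $p$ and $H_r$ stay bounded and $z$ stays $O(1/\nu)$. Over $[-1,1]^k$ the front becomes
\[\nu^{-1}Z(x+h(\nu u)).\]

\emph{Moves 3 and 4: adjusting the slopes.} During one period of $h$ the zigzag is traversed once forwards and once backwards. We suppress the backward copy. Choose a smooth $1$-periodic function $\ell\colon\RR\to(0,1]$ which equals $1$ on $[\sigma,1-\sigma]$, and equals a small constant on $[-\sigma/2,\sigma/2]$. Consider
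\[\Gamma(x,\theta):=\ell(\theta)\,Z(x+h(\theta))+g(\theta).\]
For $x=0$ and $\theta\in[\sigma/2,1-\sigma/2]$ this is $Z(\theta)+g(\theta)$. On the rest of the period its slope in the $\theta$-direction is as close to $g'$ as we like, provided that the constant is small. By \eqref{eq:slopes} and compactness we can fix $\ell$, and then $x_0\in(0,1)$, so that all $\theta$-slopes of $\Gamma$ lie in $[1/3,2]$ for $|x|\le x_0$.

Now multiply the front by $1-r\chi_1(q)(1-\ell(\nu u))$, and afterwards add $r\chi_1(q)\nu^{-1}g(\nu u)$. Both moves have rate at most $0$, and they keep $p$, $\nu z$ and $H_r$ bounded. Over
\[B_1:=(-x_0,x_0)\times(-1,1)^{k-1}\]
the front is now $\nu^{-1}\Gamma(x,\nu u)$. Hence over $B_1$ we have
\begin{equation}\label{eq:before}
p_u\in[1/3,2],\qquad z,\ p_x,\ p_v=O(1/\nu).
\end{equation}

\emph{Move 5: stretching along the direction of slope one.} Fix a closed ball $B\subset B_1$, and a cut-off function $\chi_2$ supported in $B_1$ and equal to $1$ near $B$. Use the coordinates $(x,w,v,z)$ on the front space, where $w=u-z$, and put
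\[\kappa_r:=1-r(1-\epsilon/3)\chi_2(x,w,v)\in[\epsilon/3,1].\]
To the part of the front over $B_1$ we apply the diffeomorphisms
\[(x,w,v,z)\mapsto(x,w,v,\tilde z),\qquad \tilde z=z/\kappa_r.\]
From now on the constants in $O(1/\nu)$ may depend on $\epsilon$. Points move by $O(1/\nu)$, so for large $\nu$ the move is supported over a compact subset of $B_1$.

Write $\tilde u=w+\tilde z$. By \eqref{eq:before}, the covector $dz-p\,dq$ defining a tangent plane of the front becomes
\[(1-p_u)\kappa_r\,d\tilde z-p_u\,dw+O(1/\nu)=\big(\kappa_r+(1-\kappa_r)p_u\big)d\tilde z-p_u\,d\tilde u+O(1/\nu).\]
The coefficient of $d\tilde z$ is at least $\min(1,p_u)\ge1/3$, up to the error term. No vertical tangencies appear, and we obtain an isotopy of embedded Legendrian submanifolds. The new slopes satisfy $\tilde p_x,\tilde p_v=O(1/\nu)$ and
\begin{equation}\label{eq:after}
|1-\tilde p_u|=\frac{\kappa_r|1-p_u|}{\kappa_r+(1-\kappa_r)p_u}+O(1/\nu)\le2\kappa_r+O(1/\nu).
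\end{equation}

We drop the tildes. The velocity of the front is $\gamma z(\partial_u+\partial_z)$, where
\[\gamma:=(1-\epsilon/3)\chi_2/\kappa_r\le 1/\kappa_r.\]
Thus $H_r$ is the restriction of the function $\gamma(x,u-z,v)\,z\,(1-p_u)$, and it is $O(1/\nu)$. The $z$-derivative of this function, for fixed $(q,p)$, is
\[(1-p_u)(\gamma-z\,\partial_w\gamma).\]
Along a Reeb chord over $B_1$ we have $z=O(1/\nu)$, so \eqref{eq:after} bounds this derivative by $2+O(1/\nu)$. For large $\nu$ the rate is therefore at most $3$, whatever the value of $\epsilon$.

Over $B$ we end with $\kappa_1=\epsilon/3$, so (c) follows from \eqref{eq:after} when $\nu$ is large. Concatenating the five moves by a fixed smooth reparametrisation gives (a) and (b).
\end{proof}

\subsection{Proof of Proposition \ref{prp:squeeze}}
After translating $t$ we may assume that $L\cap\{t\le0\}$ is the cylinder over $\Lambda$. Take $\mathcal U\cong J^1(\RR^k)$ as in Definition \ref{dfn:loose}. We may assume that this identification preserves the coorientation, since the map $(p,z)\mapsto(-p,-z)$, followed by a reflection in $x$ and a compactly supported isotopy of the zigzag, reverses it.

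Define $y>0$ on $\RR\times\mathcal U$ by $e^t\alpha=y\,\alpha_0$. Then
\[(\xi,\xi_y):=(yp,z)\]
identifies $\RR\times\mathcal U$ with $T^*\Omega$, where $\Omega=\RR^k\times(0,\infty)$ has the coordinates $(q,y)$. In these coordinates
\[e^t\alpha=d(y\xi_y)-\xi\,dq-\xi_y\,dy.\]
Hence, on a Lagrangian submanifold with $\xi\,dq+\xi_y\,dy=dF$, the form $e^t\alpha$ has the primitive $y\xi_y-F$. The cylinder over $\Lambda_Z$ is given by $F=yZ(x)$, and over $\{x\ge1\}$ it is the zero-section of $T^*\Omega$.

Only the part $\{t\le0\}$ of $T^*\Omega$ is known to lie in $N$. This is why we need the uniform bounds of Lemma \ref{lem:leg}. Let
\[\mathcal K:=\{q\in[-6,6]^k,\ |p|\le2R,\ |z|\le2R\}\subset J^1(\RR^k).\]
Since $\mathcal K$ is compact, $t$ tends uniformly to $-\infty$ on $\RR\times\mathcal K$ as $y\to0$. Choose $y_0$ such that $t\le-1$ on the part $y\le y_0$ of $\RR\times\mathcal K$. Let $D$ be a closed ball in the zero-section over
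\[(4,6)\times(-4,4)^{k-1}\times(y_0/2,y_0).\]
Then $D\subset L$.

\emph{Step 1: choices that are independent of $\delta$ and $\epsilon$.} Let $O$ and $T\ge1$ be given. Choose $y_1<y_0/2$ such that $t\le-T$ on the part $y\le y_1$ of $\RR\times\mathcal K$. Next choose $y_2<y_1/2$ and a non-increasing function $\varrho\colon[y_2,\infty)\to[0,1]$ with
\begin{equation}\label{eq:rho}
\varrho=1\text{ on }[y_2,2y_2],\qquad \varrho=0\text{ on }[y_1,\infty),\qquad y|\varrho'|\le\frac1{2R}.
\end{equation}
This is possible as soon as $\log(y_1/2y_2)>2R$. The set
\begin{align*}
Q:={}&\big((-4,6)\times(-4,4)^{k-1}\times(y_2,2y_2)\big)\\
&\cup\big((4,6)\times(-4,4)^{k-1}\times(y_2,y_0)\big)
\end{align*}
is open, connected and relatively compact in $\Omega$, and it contains $D$. Fix a closed ball $B'\subset B\times(y_2,2y_2)$, and an isotopy $\psi_\tau$ of $\Omega$, compactly supported in $Q$, with $D\subset\psi_1(B')$. Denote its cotangent lift by $\Psi_\tau$.

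The zero-section over $\overline Q\setminus\Int D$ lies in $O$, since each of its points has $t\le-T$ or belongs to $L\setminus\Int D$. Choose $\eta>0$ such that the disc bundle of radius $\eta$ over $\overline Q$ lies in $\{t<0\}$, and such that its part $A_0$ over $\overline Q\setminus\Int D$ lies in $O$. Put
\[A:=A_0\cup(L\setminus\Int D)\cup\{t\le-T\}.\]

\emph{Step 2: the trace of the Legendrian isotopy.} For the moment let $\delta,\epsilon\in(0,1)$ be arbitrary, and let $\Lambda_r$ be given by Lemma \ref{lem:leg}. The function $H_r$ extends to a compactly supported function on $J^1(\RR^k)$. There is therefore a constant $c'\ge1$, depending on $\delta$ and $\epsilon$, such that
\[|H_r(m^+)-H_r(m^-)|\le c'\,(z(m^+)-z(m^-))\]
for all Reeb chords. Extend $\varrho$ to a smooth function on $(0,\infty)$ which vanishes near $0$ and satisfies $0\le y\varrho'\le1/(2c')$ on $(0,y_2]$. Here we use the infinite length of the negative end.

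For $\tau\in[0,1]$ consider the points
\begin{equation}\label{eq:trace}
(q,y;\ \xi,\xi_y)=\big(q,y;\ yp,\ z+\tau y\varrho'(y)H_r\big),\qquad (q,p,z)\in\Lambda_r,\quad r=\tau\varrho(y).
\end{equation}
They form an immersed submanifold on which $\xi\,dq+\xi_y\,dy=d(yz)$, so it is Lagrangian. Two different points with the same $(q,y,\xi)$ come from the ends of a Reeb chord, say of length $l>0$. Their coordinates $\xi_y$ differ by
\[l+\tau y\varrho'(y)\big(H_r(m^+)-H_r(m^-)\big)\ge l/2.\]
For $y\le y_2$ this inequality holds by the choice of the extension. For $y\ge y_2$ it follows from $\varrho'\le0$, the bound \eqref{eq:rho}, and the fact that the rate is at most $R$. Thus \eqref{eq:trace} is embedded.

By Lemma \ref{lem:leg}(a), it differs from the cylinder over $\Lambda_Z$ only in a compact subset of $(\RR\times\mathcal K)\cap\{y\le y_1\}$, which lies in $\{t\le-T\}$. Substituting it for that cylinder, we obtain an isotopy of Lagrangian caps from $L$ to some $L'$.

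\emph{Step 3: dragging.} Over $Q$ the cap $L'$ is either the zero-section or the cylinder over $\Lambda_1$. By Lemma \ref{lem:leg}(b) there is a constant $C$, independent of $\delta$ and $\epsilon$, such that all covectors of $\Psi_\tau(L'\cap T^*Q)$ have length at most $C\delta$. Enlarging $C$, the same bound holds on
\[\Delta:=\Psi_1\big(\{(q,y)\in B',\ \xi=\delta y\,du,\ \xi_y=0\}\big).\]
We now fix $\delta$ so that $C\delta\le\eta$. Then $\Delta\subset N$, and applying $\Psi_\tau$ to the part of $L'$ over $Q$ gives an isotopy of Lagrangian caps in $N$, from $L'$ to some $L''$. Throughout both isotopies the primitive $y\xi_y-F$ has compact support in the part of the cap being modified. They are consequently induced by a compactly supported Hamiltonian isotopy of $N$.

The functions $\xi_u-\delta y$ and $\xi_y$ have Poisson bracket $\pm\delta\ne0$, so their common zero set is a symplectic submanifold of codimension two. Its image under $\Psi_1$, intersected with $\{t<0\}$, is the required $V\supset\Delta$.

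Neither $A$ nor $\Delta$ depends on $\epsilon$. The part of $L''$ which does not lie over $D$ is contained in $A$. By Lemma \ref{lem:leg}(c) and the inclusion $D\subset\psi_1(B')$, the part over $D$ is within a distance $O(\epsilon)$ of $\Delta$. Taking $\epsilon$ small finishes the proof. \qed

\section{Proofs of the main results}
\subsection{Proof of Theorem \ref{thm:moser}}
Since straightenings have compact support, every deformation below is trivial near $\{t\le-T\}$ for some $T$.

Triangulate a compact part of $L$ whose complement lies in this region. A simplex of dimension less than $n$ is contained in a hypersurface of $L$, whose cotangent bundle is a symplectic hypersurface in a Weinstein neighbourhood of $L$. Apply Lemma \ref{lem:cell} to these simplices one after the other, with $A$ the union of $\{t\le-T\}$ and the simplices already treated. The deformation becomes trivial near all of $L$, except for finitely many disjoint closed discs.

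Let $D$ be the disc from Proposition \ref{prp:squeeze}. Since $L$ is connected, a compactly supported isotopy of $L$ moves these finitely many discs into $\Int D$. Its inverse moves $L\setminus\Int D$ into their complement, and it extends to a compactly supported Hamiltonian isotopy of $N$. By Lemma \ref{lem:move} we may therefore assume that the deformation is trivial on an open set $O$ containing $L\setminus\Int D$ and some $\{t\le-T\}$.

Proposition \ref{prp:squeeze} now provides $A\subset O$ and $\Delta\subset V$. As $n\ge3$, we have $\dim\Delta=n<2n-2=\dim V$. By Lemma \ref{lem:cell}, a further straightening makes the deformation trivial on a neighbourhood of $A\cup\Delta$. By the proposition, $L$ can be moved into this neighbourhood by a Hamiltonian isotopy. A last application of Lemma \ref{lem:move} straightens the deformation along $L$. \qed

\subsection{Proof of Theorem \ref{thm:caps}}
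Let $(f_b,F_{b,s})$, $b\in P$, be formal caps which are genuine for $b\in\partial P$. We may assume that they are genuine for $b$ near $\partial P$.

\emph{Step 1: passing to codimension zero.} Glue a neighbourhood of the zero-section in $T^*L$ to the negative end, using a standard neighbourhood of $\Lambda$. This gives an exact model $(N,\lambda)$ with a negative end, in which $L$ is a cap with $\lambda|_{TL}=0$. We are free to shrink $N$ to a smaller neighbourhood of the union of $L$ and some $\{t\le-T\}$.

Extend $F_{b,1}$ to a symplectic bundle isomorphism $TN|_L\to f_b^*TX$, and then extend $F_{b,s}$ to a homotopy of isomorphisms $G_{b,s}$. By the tubular neighbourhood theorem, $G_{b,0}=dg_b$ along $L$ for a family of embeddings $g_b\colon N\to X$ extending $f_b$. All of these maps can be taken to be the identity on the end. For $b$ near $\partial P$, Weinstein's theorem allows us to take $g_b$ symplectic and $G_{b,s}=dg_b$.

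The forms $\eta_{b,s}:=G_{b,1-s}^*\omega$ are non-degenerate, and they join $d\lambda$ to $g_b^*\omega$ along $L$. Conversely, an invariant connection on the bundle
\[GL(2n,\RR)\to GL(2n,\RR)/Sp(2n,\RR)\]
lifts any such path of forms to a path of isomorphisms starting at $dg_b$. Constant paths lift to constant paths, and the given $G_{b,s}$ can be deformed to the lift of $\eta_{b,s}$. It therefore suffices to deform the pairs $(g_b,\eta_{b,s})$ until the paths are constant.

\emph{Step 2: passing to Liouville forms.} By the cohomological condition, $g_b^*\omega$ has a primitive $\mu_{b,1}$ which equals $\lambda$ on the end and depends smoothly on $b$. In the exact case we take the pull-back of the Liouville form of $X$. For $b$ near $\partial P$ the difference $\mu_{b,1}-\lambda$ is closed. In the exact case it is then the differential of a function vanishing on the end.

Interpolate linearly from $\lambda$ to $\mu_{b,1}$, with a parametrisation that is constant near $s=0,1$. Apply (G1) with $K=L$, relative to the end of $L$ and to the boundary of $P\times[0,1]$, and shrink $N$. We obtain a deformation $\mu_{b,s}$ which is trivial near some $\{t\le-T\}$, ends at $\mu_{b,1}$, and is still the linear interpolation for $b\in\partial P$. Moreover $d\mu_{b,s}$ is homotopic to $\eta_{b,s}$ relative to the same sets. We may thus assume that $\eta_{b,s}=d\mu_{b,s}$.

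\emph{Step 3: straightening.} Let $\phi_{b,s}$ be given by Theorem \ref{thm:moser}. For $\tau\in[0,1]$ consider the embedding $g_b\circ\phi_{b,\tau}$ together with the path
\begin{equation}\label{eq:path}
s\mapsto\phi_{b,\tau}^*\,d\mu_{b,s},\qquad s\in[\tau,1].
\end{equation}
Near $L$ this path starts at $d\lambda$, and it ends at $(g_b\circ\phi_{b,\tau})^*\omega$. For $\tau=0$ we recover the given data. The path is constant when $\tau=1$, and also when $b\in\partial P$. In both cases $g_b\circ\phi_{b,\tau}|_L$ is therefore a Lagrangian cap.

In the exact setting, in both of these cases, $\mu_{b,1}-\mu_{b,\tau}$ is the differential of a function vanishing on the end. So is $\phi_{b,\tau}^*\mu_{b,\tau}-\lambda$ near $L$. Hence these caps are exact. This is the required deformation. \qed

\subsection{Proof of Theorem \ref{thm:emb}}
Let $W_i$ be the union of the first $i$ handles of $W$, and let $K_i$ be its skeleton. The Liouville flow identifies $W_i\setminus K_i$ with $(-\infty,0]\times\partial W_i$. The difference $K_{i+1}\setminus K_i$ is the stable disc of the next critical point, and in $W_i\setminus K_i$ it is the cylinder over the attaching sphere.

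We claim that every deformation of $\lambda$ on $\Int W$ can be straightened along the skeleton $K$ of $W$. Suppose that it is trivial near $K_i$. If the next handle has index less than $n$, its stable disc is subcritical and isotropic. A compact part of it therefore lies in a symplectic hypersurface, by the isotropic neighbourhood theorem, and Lemma \ref{lem:cell} applies. If the index is $n$, the stable disc is a Lagrangian cap of a loose sphere in $\Int W\setminus K_i$, and Theorem \ref{thm:moser} applies. In both cases the straightening is supported away from $K_i$, so the deformation becomes trivial near $K_{i+1}$. The claim follows by induction.

Now let $(g_b,\eta_{b,s})$ be formal symplectic embeddings which are exact for $b$ near $\partial P$. By (G1) we may assume that $\eta_{b,s}=d\mu_{b,s}$ on $\Int W$, for a deformation which ends at $g_b^*\lambda_X$ and which is the linear interpolation for $b\in\partial P$. Straighten it along $K$. As in \eqref{eq:path}, the maps $g_b\circ\phi_{b,\tau}$ form a homotopy of formal embeddings of a neighbourhood of $K$. They are genuine and exact when $\tau=1$ or $b\in\partial P$.

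Finally, let $Z_W^a$ and $Z_X^a$ denote the Liouville flows. The operation
\[j\mapsto Z_X^a\circ j\circ Z_W^{-a},\qquad a\ge0,\]
acts on formal embeddings, the paths of forms being pulled back and multiplied by $e^a$, and it preserves exact embeddings. For large $a$ the image $Z_W^{-a}(W)$ lies in any given neighbourhood of $K$. We first deform the given family by increasing $a$ from $0$ to such a value, and then apply the operation to the above homotopy. \qed

\subsection{Proof of Corollary \ref{cor:symp}}
(1) Restriction to $W$ maps exact symplectomorphisms of $\overline W$ to exact embeddings $W\to\overline W$, and formal symplectomorphisms to formal embeddings. Both maps are Serre fibrations, by Hamiltonian and smooth isotopy extension.

Each non-empty fibre is a translate of the fibre over the inclusion, and that fibre is contractible. Indeed, conjugation by the time-$a$ Liouville flow turns an element which is the identity on $W$ into one which is the identity on $Z^a_W(W)$, and these domains exhaust $\overline W$ as $a\to\infty$. By Theorem \ref{thm:emb}, the inclusion in the statement is therefore injective on $\pi_0$ and an isomorphism on all higher homotopy groups.

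For surjectivity on $\pi_0$ we use a back-and-forth argument, in the spirit of \cite{EOY}. Let $g$ be a formal symplectomorphism, and write $W^a=Z_W^a(W)$. Theorem \ref{thm:emb} gives an exact embedding $j\colon W^a\to\overline W$ in the formal class of $g$. Choose $a'\ge a+1$ with $j(W^a)\subset\Int W^{a'}$, and an exact embedding $j'\colon W^{a'}\to\overline W$ in the formal class of $g^{-1}$.

The composition $j'\circ j$ is formally isotopic to the inclusion, and hence isotopic to it through exact embeddings. After composing $j'$ with a Hamiltonian diffeomorphism, we may assume that $j'\circ j$ is the inclusion. Repeating this step with $j'$ in place of $j$ gives an exact embedding of a larger domain, which extends $j$ and whose image contains $W^{a'}$. Continuing in this way, we extend $j$ to an exact symplectomorphism of $\overline W$. It lies in the component of $g$, because their restrictions to $W$ are formally isotopic.

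(2) A displacing isotopy, together with the path of pulled-back symplectic forms, gives a formal symplectic embedding $W\to\overline W\setminus W$ which is formally isotopic to the inclusion in $\overline W$. The Liouville flow of $\overline W\setminus W$ exists for all positive times, so Theorem \ref{thm:emb} deforms it to an exact embedding in $\overline W\setminus W$. By the same theorem applied to $\overline W$, this embedding is joined to the inclusion by exact embeddings. Such a path extends to a compactly supported Hamiltonian isotopy. \qed

\end{document}
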